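# Spanning Tree Covers for Minor-Free Graphs: O(1) Trees Suffice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Planar and minor-free metrics can be covered by a constant number of trees with distortion $1+\varepsilon$. The trees in those covers are not subgraphs of the input graph. For spanning trees, the best published bound is $O(\log^2 n)$ trees, even in planar graphs.

We remove the dependence on $n$. For all $r$ and $\varepsilon$, every edge-weighted $K_r$-minor-free graph has $O_{r,\varepsilon}(1)$ spanning trees such that each distance is preserved within a factor $1+\varepsilon$ in one of them. This gives tree covers of constant size and constant lightness, and path-reporting distance oracles of linear size and constant query time.

The main tool relates different distance scales: places that can be bypassed at many scales obey a packing bound, as if they lay in a doubling space.

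## 1 Introduction

A *$(1+\varepsilon)$-tree cover* of a graph $G$ is a family of trees that dominate its shortest-path metric and preserve each distance within a factor $1+\varepsilon$ in at least one tree. Chang, Conroy, Le, Milenković, Solomon and Than proved that $O(1)$ trees suffice for planar graphs [CCL+23] and for minor-free graphs [CCL+24].

Their trees use auxiliary edges, and replacing these by paths of $G$ creates cycles. A cover is *spanning* if all its trees are subgraphs of $G$. This is the version needed to send messages along a tree, to report paths, or to bound the weight of the cover. In [CCL+23], spanning covers of constant size are obtained only for unweighted graphs of constant diameter.

**Question 1.1.** Do planar graphs, or all minor-free graphs, have spanning $(1+\varepsilon)$-tree covers of constant size?

### 1.1 Our contributions

**Theorem 1.2.** For every $r$ and every $\varepsilon\in(0,1)$ there is a number $C(r,\varepsilon)$ such that every connected $K_r$-minor-free graph with positive edge weights has a spanning $(1+\varepsilon)$-tree cover with at most $C(r,\varepsilon)$ trees.

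The bound is independent of the number of vertices and of the weights. It is very large, and we make no claim about construction time. Applications are in Section 8.

### 1.2 Techniques

We grow each tree by a modified Dijkstra search. The search is held up at the boundaries of selected *zones*, of all sizes, so that each zone is entered from a prescribed side. There are two difficulties.

**Delays at all scales.** A long path meets zones of unboundedly many sizes, so a small relative loss per scale is not good enough. We place zones only where a shortest path can be bypassed. If paths can be bypassed at many scales at many nearby places, the bypasses form a $K_{r,r}$ minor. Such places are therefore sparse, and can be served by *highways* that are not delayed. Away from highways, only $O(r)$ scales matter at each point (Section 3).

**Making two branches meet.** Steering two branches of the tree into a small ball does not make them meet. We steer them through nested *horns* of decreasing width. At scales without bypasses, the graph does this by itself. The same minor argument shows that $O(r)$ horns suffice (Section 4).

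Section 5 labels the zones with a constant number of labels. Section 6 builds a tree for each list of at most $r+3$ labels. Section 7 finds a good list for each pair of vertices.

### 1.3 Related work

Gupta, Kumar and Rastogi [GKR01] gave spanning covers of planar graphs with distortion 3 and $O(\log n)$ trees. Elkin and Shabat [ES25] obtained distortion $1+\varepsilon$ with $r^{O(1)}\varepsilon^{-1}\log^2 n$ spanning trees, strengthening the non-spanning result of [BFN19]. See [ES26] for further trade-offs, and [LPTT26] for non-spanning covers by three trees.

Spanning covers of constant size are known for doubling graphs [CCL+25]. The idea of protecting a highway from all smaller scales comes from that paper. Metric weak coloring orders were studied in [BP24]. Enlarging a set by absorbing smaller sets is a standard device; see [LS05].

## 2 Preliminaries

Assume $r\ge4$. Let $\lambda_{r+1}$ be a sufficiently large power of 4, depending on $r$ and $\varepsilon$. Put

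$$\lambda_n=\lambda_{n+1}^{1000r},\quad \lambda_*=\lambda_{r+1},\quad \mu=\lambda_0,\quad M=\mu^{5000r},\quad \Lambda=M^{100},\quad s_i=\Lambda^i .$$

Finally, let $p$ be a sufficiently large multiple of 20, let $\Pi=\Lambda^{10p}$, and let $\varepsilon'=10^{-9}\varepsilon$.

The notation $O(\cdot)$ hides dependence on $r$ only. *Bounded* means bounded in terms of $r$ and $\varepsilon$. Before Section 5, such bounds do not depend on $p$.

Scale and round the weights, and subdivide, so that $G$ is unweighted and every original edge is a path of length at least $\Pi^{10}$. The rounding error can be made arbitrarily small. A spanning tree of the subdivision gives one of the original graph, by dropping incomplete edges.

Scales are powers of two, constructions stop at scale $\Pi$, and we suppress rounding. We write $d$ for distance, $B(x,\rho)$ for balls and $N(Y,\rho)$ for neighborhoods. A *geodesic* is a shortest path. The *slack* of a walk is its length minus the distance between its ends.

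### 2.1 Tops and cells

We use two published results.

- **[Shortcut partitions.]** [CCL+24, Theorem 1.2] For every $t$, $G$ has a partition into connected clusters of diameter at most $t$ with the following property. The clusters of any $u,v$ are joined in the cluster graph by a path with $O(\lceil d(u,v)/t\rceil)$ edges, all of whose clusters meet one shortest $u$–$v$ path.
- **[Weak coloring.]** [HOQ+17] Every $K_r$-minor-free graph has a linear order such that, for all $h$ and $z$, only $O(h^{r-1})$ vertices are the highest vertex of a path of length at most $h$ starting at $z$.

For each *resolution* $t$, fix such a partition, such an order on its cluster graph, and a center in each cluster. A *$t$-region* is a set $X=N(Y,\rho)$, where $Y$ is a walk and $\rho\ge t$. Its *size* is $\max(|Y|,\rho)$. Its *top*, $\mathrm{top}_t(X)$, is the center of the highest cluster that meets $X$.

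**Lemma 2.1.** For each $t$ and $A\ge1$ there are vertex sets $\mathrm{Up}(z)$ of size $O(A^r)$, and a coloring $\chi$ with $O(A^r)$ colors that is injective on each of them. Every $t$-region of size at most $At$ that contains $z$ has its top in $\mathrm{Up}(z)$.

*Proof.* Join $z$ to $Y$, move along $Y$ in steps of length at most $t$, and then move to the highest cluster. Every shortest path between consecutive points lies in the region. Hence the top is the highest cluster on a path of length $h=O(A)$ from the cluster of $z$. Let $\mathrm{Up}(z)$ consist of the centers of all clusters reachable in this way.

Of two members of $\mathrm{Up}(z)$, the higher is reachable in this way from the lower within $2h$ steps. Greedy coloring gives $\chi$. ∎

In particular, intersecting regions whose tops have the same color have the same top.

The *type* of $z$ is the set of pairs $(\chi(w),\lfloor d(z,w)/t\rfloor)$ with $w\in\mathrm{Up}(z)$. The number of types depends only on $r$ and $A$.

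**Lemma 2.2.** Let $Y$ be a walk of length at most $At$ and slack at most $t$, where $A\ge100$. The vertices of $N(Y,100t)$ of any one type lie within $O(t)$ of two points of $Y$.

*Proof.* The top $w$ of $N(Y,100t)$ is in the Up set of each of them. So their distances to $w$ agree up to $t$. Also, $w$ is within $101t$ of $Y$. ∎

The *$t$-cell* with center $w$ is $\{y:\mathrm{top}_t(B(y,t))=w\}$. It lies in $B(w,2t)$, and a ball of radius $t$ meets $O(1)$ cells. The *color* of the cell consists of $\chi(w)$ and the type of $w$, for $A=\mu^4$. Distinct cells of one color are more than $2t$ apart. Lemma 2.2 gives the following.

**Corollary 2.3.** Let $V$ be a geodesic of length $\ell$, and let $\lambda_*\le\lambda\le\mu$. Forbid $O(1)$ pairs consisting of a color and a scale $Q\in(\ell/\lambda^3,\ell/\lambda]$. Then the middle third of $V$ has a subpath of length $\ell/\lambda^2$ that is more than $100Q$ from the center of every forbidden $Q$-cell.

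### 2.2 Pinches

A vertex $w$ is a *$(b,L)$-mark* of $x$ in either of two cases:

- $w$ is the top of a $t$-region of size at most $L$ that contains $B(x,10b)$, where $b\le t\le L$;
- $w$ is a *beacon* of radius $\varrho\in[b,L]$, and $B(x,10b)\subseteq B(w,\varrho)$.

Beacons are defined in Section 2.4.

A vertex $x$ of a directed geodesic is *$(b,L)$-pinched* if every walk of length at most $L$ from an earlier vertex of the geodesic to a $(b,L)$-mark of $x$ meets $B(x,b)$. Otherwise $x$ is *$(b,L)$-open*, and a violating walk is a *bypass*. A pinched vertex stays pinched when $b$ increases or $L$ decreases.

**Lemma 2.4.**

(a) Let $z,x,x'$ lie in this order on a geodesic, with $x$ $(b,L)$-pinched and $x'$ $(b',L)$-pinched. Suppose $b\le b',b_0$, $d(z,x)\ge10b_0$, $d(x,x')\ge50b'$ and $d(z,x')\le L/100$. Then every walk of length at most $L/2$ from $B(z,b_0)$ to $B(x',10b')$ meets $B(x,b)$.

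(b) Let $\gamma$ be a geodesic from $c$ to $\mathrm{top}_{L/64}(B(c,L/4))$. Suppose $x$ is $(b,L)$-pinched on a geodesic that earlier meets $B(c,b_0)$, and $10(b+b_0)\le d(c,x)\le L/100$. Then $\gamma$ meets $B(x,b)$.

*Proof.* In (b), the end of $\gamma$ is a mark of $x$. Prefix $\gamma$ with a path from the geodesic to $c$; this prefix avoids $B(x,b)$.

For (a), take $c=z$. Then $\gamma$ meets $B(x',b')$, and the rest of $\gamma$ is too far from $z$ to meet $B(x,b)$. Extend the given walk back to $z$, and forward along this rest. The result meets $B(x,b)$, and the added parts do not. ∎

A walk *shadows* a subpath $V$ of a directed geodesic at radius $b$ if, whenever $z$ precedes $x$ on $V$ by at least $100b$, it has a subwalk from $B(z,b)$ to $B(x,b)$.

Whenever part (a) forces a walk through the balls around all vertices of $V$, that walk shadows $V$. To see this, stop it at its first visit to the later ball and apply (a) again.

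### 2.3 A packing lemma

**Lemma 2.5.** Fix a vertex $x$ and a set of *sites*. Suppose each site $a$ has a connected subgraph $T_a$ and $r$ walks that start in $T_a$ and lie in pairwise disjoint annuli around $x$. Suppose also that:

1. each $T_a$ and each walk is a union of boundedly many geodesics;
2. the annuli and the last vertices of the walks come from bounded sets;
3. every geodesic meets boundedly many $T_a$.

Then the number of sites is bounded.

*Proof.* Otherwise, many sites share their annuli and last vertices. By 1 and 3, the subgraph and walks of one site meet boundedly many $T_b$. So we can choose $r$ of these sites such that the subgraph and walks of each avoid the subgraphs of the others.

Cut each walk after its last visit to its own $T_a$. The remainder is nonempty, since its last vertex also lies on the walk of another site. In each annulus, the $r$ remainders form a connected set adjacent to all $r$ subgraphs. This is a $K_{r,r}$ minor, and hence a $K_r$ minor. ∎

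To verify condition 3 we use *direct* paths. These are paths to $x$ whose remaining length from each vertex $z$ is at most $3d(z,x)$. Every geodesic is covered by two direct paths: split it at its nearest vertex to $x$.

### 2.4 Highways

Sections 3 and 4 produce geodesics called *candidates*. They will satisfy:

> (∗) Every ball of radius $100L$ meets boundedly many candidates of length in $[L,2L)$.

A candidate is in *batch* $k$ if its length is in $(\Lambda^{kp},\Lambda^{(k+1)p}]$. Put $\delta_k=\Lambda^{kp-p/2}$. A *gap* is a formal connection between two vertices, with a *weight* at least their distance. Gaps are filled in later.

**Lemma 2.6.** There are subpaths of the candidates, called *highways*, with the following properties.

- **[Separation.]** Distinct highways of batches $k\le k'$ are at distance at least $\delta_k$.
- **[Express paths.]** The ends of a candidate $P$ of batch $k$ are joined by an *express path*. It consists of at most $p^4$ gaps of weight at least $\delta_k$ and subpaths of highways of batch at least $k$. Its slack and its total gap weight are at most $|P|\Lambda^{-p/5}$.

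*Proof.* Process candidates by decreasing dyadic length. Within one dyadic class, follow a bounded coloring in which candidates within ten times that length of each other differ.

An *obstacle* for $P$ is a highway of an older batch, or the union of the highways of an earlier candidate of batch $k$. Walk along $P$. On coming within $\delta_k$ of an obstacle, remove the part of $P$ up to the last vertex that close to it, and at least $\delta_k$ in any case. What remains forms the highways of $P$.

If a removed part is shorter than $\Lambda^{p/4}\delta_k$, replace it by a gap. Otherwise, hop to the obstacle, follow the highway or the express path of the earlier candidate, and hop back. This costs a factor $1+O(\Lambda^{-p/4})$. The recursion depth is at most $Dp$, with $D$ bounded. This gives the slack bound.

Only $Dp$ earlier candidates of batches $k$ and $k+1$ come near $P$, and at most one highway of an older batch does. Each obstacle cuts a candidate once, and it lies next to the ends of that cut. So $O((Dp)^2)$ highways of batch $k+1$ come near $P$.

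Hence each candidate has $O((Dp)^2)$ removed parts. After erasing loops, an express path has $O((Dp)^3)$ gaps, each of weight $O(\Lambda^{p/4}\delta_k)$. ∎

On each highway of batch $k$, and for each scale $\varrho\le\delta_k/10$, place *beacons of radius $\varrho$* at spacing $\varrho/\mu$. By separation, every vertex is within $\varrho$ of only $O(\mu)$ beacons of radius $\varrho$.

The constructions of Sections 3 and 4 run together, in decreasing order of scale. A pinch of radius $b$ depends only on batches whose candidates are longer than $\Lambda^{p/2}b$. Those batches are already complete, so there is no circularity.

## 3 Routes with few bypasses

### 3.1 Construction

An *arc of index $j$* is a directed geodesic of length in $[s_{j-20},s_{j-15}]$. It has a *key*, which is a vertex within $2s_{j-25}$ of its end. It also has a *history*, which is a set of indices.

For each pair at distance more than $\Pi^2$, take a geodesic $P$ and the $j$ with $s_{j-16}<|P|\le s_{j-15}$. Split $P$ at its nearest vertex to $w=\mathrm{top}_{s_{j-25}}(N(P,s_{j-25}))$. Direct both halves toward this vertex. A half shorter than $s_{j-20}$ becomes a gap. The other halves are *legs*: arcs with key $w$ and empty history.

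Each leg has a *route*, which is a sequence of *pieces* (subpaths of arcs), express paths and gaps. Initially the route is the leg, with a trivial gap of weight $|\text{leg}|/\Lambda$ at each end. Gaps count toward length by their weight, and adjacent gaps merge.

We run rounds $i$ in decreasing order. Round $i$ acts on the routes of all legs of index $j>i$. The *age* of such a route is $\min(j-i,60)$.

A vertex of an arc is *$i$-pinched* if it is $(s_{i+1},s_{i+20})$-pinched on that arc. An *$i$-run* is a maximal subpath of $(s_i,s_{i+21})$-open vertices that contains a vertex that is not $i$-pinched. A run has length at least $s_{i+1}/2$, and it exists only on arcs of length at least $s_{i+1}$.

The *radius* of a vertex of a piece is the least $\varrho\in\{s_i,s_{i+1},s_{i+2}\}$ for which one of the following lies within $2000\varrho$ of it:

- a $(\varrho,s_{i+20})$-pinched vertex of its arc;
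- the first vertex of its arc;
- the key of its arc, provided $\varrho\ge s_{j-25}$, where $j$ is the index of the arc.

The radius exists, because the vertex was in no $(i+1)$-run.

**Step 1.** Turn the $1000s_i$ vertices after each $i$-run into gaps. Intersect the remaining pieces with the $i$-runs. Cut the results into *segments* of length at most $2s_{i+3}$, with cuts at least $s_{i+3}$ apart. Assign to each end of a segment its $2^{15}\varrho$-cell, where $\varrho$ is its radius. The *class* of a segment consists of the age of its route, the size of its history and its last cell.

**Step 2.** Among segments with the same class and the same first cell, keep one of least length. All the others use it instead. Insert a gap of weight $2^{17}\varrho$ at each end of radius $\varrho$.

**Step 3.** Put $\tau=s_{i-25}$. Divide each kept segment into blocks of length $s_{i-15}$, numbered from its end. Process the block numbers in decreasing order.

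Each surviving segment computes $w=\mathrm{top}_\tau(N(\text{block},\tau))$, and picks a vertex $q$ of the block within $2\tau$ of $w$. Among segments with the same class and the same $w$, one with the shortest remainder after $q$ survives. The others stop at their own $q$ and pass to the survivor's $q$.

The parts of blocks before $q$ become arcs of index $i$ with key $w$. The survivor's part after $q$ becomes an arc whose key is its last vertex. Parts shorter than $s_{i-20}$ become gaps. Consecutive arcs are joined by gaps of weight $s_{i-16}$. A new arc has the history of the segment on which it lies, together with $i$.

**Step 4.** Put $K=30r+20$. A vertex of a piece is *heavy* if the histories of the pieces passing within $s_{i+4}$ of it contain at least $K$ indices in total. The *sites* form a maximal $10s_{i+4}$-separated set of heavy vertices.

From each site, take the geodesic of Lemma 2.4(b) with $L=s_{i+9}$. Place *anchors* at spacing $s_{i+4}$ on its first $s_{i+7}$ vertices, starting at the site.

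Scan each route of age 60. At a heavy vertex $z$, look ahead for length $3s_{i+6}$, stopping at any gap of weight at least $s_{i+6}/\sqrt\Lambda$. Let $z'$ be the last piece vertex seen that is within $10s_{i+4}$ of an anchor.

- If $d(z,z')<s_{i+5}$, replace the route from $z$ to $z'$ by a gap.
- Otherwise, declare the geodesic between anchors near $z$ and $z'$ a candidate. Use its express path, flanked by two gaps.

These gaps have weight $2s_{i+5}$, and they also inherit the weight of any gaps removed. Then continue the scan.

Every arc is a subpath of an original leg. Arcs are discarded or shortened, but never moved.

### 3.2 Analysis

**Lemma 3.1.** In every round $i$:

(a) The pieces meeting a ball of radius $s_{i+9}$ have at most $K+71$ indices in their histories in total.

(b) The segments passing within $s_{i-25}$ of a vertex have boundedly many classes. The arcs of index $j$ passing within $s_{j-25}/2$ of a vertex have boundedly many keys.

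(c) A ball of radius $s_{i+9}$ contains boundedly many sites. Hence (∗) holds for these candidates.

*Proof.* (a) Routes of age below 60 pass only to routes of the same age. So an index above $i+70$ was, in round $i+6$, in the history of a piece of a route of age 60. That piece passed through the same vertex and survived Step 4. Such a vertex was not heavy for the radius $s_{i+10}$. Thus fewer than $K$ such indices occur.

(b) Induct on the size of the history, which is bounded by (a). Keys of legs are covered by Lemma 2.1.

Consider the last vertex of a segment passing near $z$. It is within $O(\varrho)$ of $z$, of one of boundedly many keys, or of the geodesic given by Lemma 2.4(b). So it lies in one of boundedly many cells.

The key of a new arc near $z$ is determined by the class, the block number and a top in $\mathrm{Up}(z)$.

(c) Let $x$ be the center of the ball. For each site, choose $r$ of its indices $J\ge i+20$, at least 30 apart. For each of them, choose a piece vertex near the site whose history contains it. The *thread* of such a vertex is its original leg, up to that vertex. Let $T_a$ consist of these threads, joined to the site by geodesics.

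The chosen vertex was in a $J$-run. So it has a bypass, which starts on its thread and lies in the annulus with radii $s_J/2$ and $4s_{J+21}$ around $x$. We may replace the bypass by a chain of boundedly many short geodesics. The indices come from a bounded set by (a), and so do the marks. It remains to check condition 3 of Lemma 2.5.

Let a direct path $\pi$ meet a thread at $z$. The end of the thread lies in a nested sequence of arcs. Let $\sigma$ be the smallest of these that contains $z$. Suppose first that the next arc was created from a segment $V\subseteq\sigma$, in round $J$. By (a) we may fix $J$. The part of $\pi$ within $s_{J+14}$ of $x$ is covered by boundedly many balls of radius $s_{J-26}$.

*Case 1: $z\in V$.* Then $V$ survived the block containing $z$. There are boundedly many choices for its class, block number and top, and these determine $V$.

*Case 2: $z$ precedes the first vertex $y$ of $V$.* Let $n\ge J+3$, and consider the vertex of $\sigma$ at distance $1000s_n$ before $y$.

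- Either this vertex is $(n-1)$-pinched.
- Or it lies in an $(n-1)$-run. The next vertex after the run is $(s_{n-1},s_{n+20})$-pinched. By Step 1, it is at least $1000s_{n-1}$ before $y$.

So between $z$ and $y$ there are checkpoints at distances $d_1>d_2>\cdots$ from $y$, with consecutive ratios in $[\Lambda,\Lambda^4]$. Checkpoint $m$ and the vertex $y$ are both $(d_m/1000,\Lambda^{16}d_m)$-pinched.

Apply Lemma 2.4(a) repeatedly, with $x'=y$. It shows that $\pi$ passes within $d_m/1000$ of checkpoint $m$, as long as $d_m\ge s_{J+10}$. Now apply Lemma 2.4(b) from the last such place, or from $z$ if there is none. The pinched vertices near the two ends of $V$ lie near boundedly many geodesics of length at most $s_{J+20}$.

If an end of $V$ is instead near the first vertex of $\sigma$, it is near $z$. If it is near the key, then $|\sigma|\le s_{J+12}$, and (b) applied at $z$ leaves boundedly many keys.

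So both cells of $V$ come from a bounded set. By Step 2, there are boundedly many $V$.

In both cases we get boundedly many legs. A geodesic passes near boundedly many of the sites.

Finally, if $\sigma$ is the last arc, the end of the thread is $i$-pinched. The argument of Case 2, with $J=i$, places it near one of boundedly many geodesics. ∎

**Lemma 3.2.** Consider the route of a leg of length $L$.

(a) Its pieces have total length at most $L$. The total length removed from pieces over all rounds is $O(L)$.

(b) A part of the route obtained from a subpath of an arc exceeds the length of that subpath by at most three times its gap weight.

(c) The total gap weight is at most $L\Lambda^{-1/3}$.

*Proof.* Steps 2 and 3 never increase the total length of pieces, and they raise the history size by one. With Lemma 3.1(a), this gives (a).

An express path exceeds the length of the part it replaces by less than $s_{i+5}$. Its flanking gaps stop all later scans, so each unit of weight is inherited at most once. This gives (b).

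For (c), let $\Gamma$ be the total weight. Gaps at cuts, between blocks, and at the ends of runs contained in a piece cost an $O(1/\Lambda)$ fraction of the length removed.

Suppose a run, or the $1000s_i$ vertices after it, reaches the end of a piece. Let $\gamma$ be the weight of the adjacent gap. Then $\gamma\ge s_i$, and that end has radius at most $\min(\gamma,s_{i+2})$. So the new weight is $O(\min(\gamma,s_{i+2}))$. At most three rounds have $s_i\le\gamma\le s_{i+2}$, and later contributions decrease geometrically. These charges therefore multiply $\Gamma$ by $O(1)$.

An operation of Step 4 at $z$ creates weight $O(s_{i+5})$. Let $I$ be the part of the route from $s_{i+6}$ before $z$ to $2s_{i+6}$ after it. One of the following holds.

1. The operation removes length at least $s_{i+6}$.
2. The gaps meeting $I$ have weight at least $s_{i+6}/\sqrt\Lambda$.
3. The first or last third of $I$ has no vertex on an arc of index above $i+30$.

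Indeed, suppose 2 and 3 fail. Then these two thirds contain vertices $x_0$ and $x$ of one arc, and $x$ is $i$-pinched. By (b), the route from $x_0$ to $z$ stays far from $x$. Continue it to the site near $z$, and then along the geodesic of that site to a mark of $x$. This geodesic must pass within $s_{i+1}$ of $x$. So $x$ is near an anchor, and 1 holds.

Charge the operation to the removed length, the gaps, or the recently created pieces, respectively. Each unit is charged $O(1)$ times per round. A piece is charged in $O(1)$ rounds, and the charges to a gap decrease geometrically after $O(1)$ rounds. Hence $\Gamma=O(\Lambda^{-1/2})(L+\Gamma)$. ∎

## 4 Horns

### 4.1 Construction

We generate *states* of two kinds. Each has a *scale* and a *phase* $n$, and we write $\lambda=\lambda_n$.

- A *node* of scale $R$ is a top $y$ at resolution $R/\lambda$.
- A *window* of scale $\ell$ is a subpath $V$, of length $\ell$, of a directed geodesic $\nu$. It must be *thin*: all its vertices are $(\ell/\lambda^{20},\lambda^{20}\ell)$-pinched.

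A *stage* consists of a region, its top, and a connected *core* leading to the top. Some transitions record a *context* $(B,L)$. Its *annulus* has radii $B/20$ and $10L$. A state carries all contexts recorded along its ancestry.

**Pair stages.** For a pair $u,v$ with geodesic $P$, choose a scale $\rho\in(\varepsilon|P|/200,\varepsilon|P|/100]$, and put $R=\rho/128$. Let $y=\mathrm{top}_{R/\mu}(N(P,\rho))$. The core is $P$ together with a shortest path from $P$ to $y$. This gives a node $y$ of scale $R$ and phase 0.

**Detours.** Let $x$ be a $(B,L)$-open vertex after $y$ on $\nu$, found in phase $n$. A *detour* into phase $n'$ is the stage with region $B(y,d(y,x))$, resolution $B/(\lambda_n\lambda_{n'})$ and top $y'$. Its core is a geodesic from $y$ to $y'$.

The stage is *stuck* in either of two cases:

- $B(y',B/10)$ lies in its region;
- $y$ is a node of scale $R$, and $B(y',R/100)$ lies in an $(R/\lambda)$-region of size at most $\mu^{30}R$ with top $y$.

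A detour that is not stuck records $(B,L)$, and gives a node $y'$ of scale $B/\lambda_n$.

**From a node.** Take the stage with region $B(y,R)$, resolution $R/\lambda$, top $g$, and core a geodesic $\nu$ from $y$ to $g$. If it is stuck, with $B=R/10$, stop.

Otherwise, the *neck* is the part of $\nu$ at distance between $R/10$ and $R/3$ from $g$.

- If all neck vertices are $(R/\lambda^{23},\lambda^{17}R)$-pinched, call $g$ a *gate*. Pass to the window of length $R/\lambda^3$ at distance $0.3R$ from $g$.
- Otherwise, replace this stage by a detour from $y$ to an open neck vertex, in the same phase.

**From a window.** Put $b=\ell/\lambda^{20}$. Consider each subpath $V'$ of length $\ell/\lambda^2$ in the middle third of $V$. If $V'$ is thin, it is a new window.

Otherwise, fix a $(b/\lambda^2,\lambda^{18}\ell)$-open vertex $x\in V'$ and move to phase $n+1$, as follows.

- If all vertices of $\nu$ within $b/\lambda^2$ of $x$ are $(b/\lambda^3,\lambda^{10}b)$-pinched, make a *switch*. Record $(b/\lambda^2,\lambda^{18}\ell)$, and pass to the window of length $b/\lambda^{5/2}$ at $x$. This window is thin in phase $n+1$.
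- Otherwise, make a detour to such an open vertex, from the vertex $y$ that lies $128b$ before it. Add $B(y,b)$ to its core.

**Heavy states.** Consider a state of scale $\varrho$ that has just recorded a context. Look at all states within $10\varrho$ of it that are the first in their ancestry to have scale at most $\varrho$.

The state is *heavy* if these states carry $r$ contexts with pairwise disjoint annuli of inner radius at least $\kappa^2\varrho$. Here $\kappa=2^{70}$ for a node, and $\kappa=\lambda_n^{50}$ after a switch from phase $n$. Heavy states have no successors. For each kind, phase and scale, the *sites* form a maximal $128\varrho$-separated set of heavy states.

A heavy node is joined to its site by a *tip path*.

After a heavy switch in a window $V$ of scale $\ell$, take the geodesic of Lemma 2.4(b) from the site, with $L=128\ell$. Its first $\ell/\lambda^2$ vertices form a candidate.

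Let $V^*$ be the part of $V$ between $\ell/(4\lambda^2)$ and $\ell/(2\lambda^2)$ after $x$. Put $b_m=b/\lambda^{3m}$. For $m=0,1,\dots$, trim $1000b_m$ from each end of $V^*$, and test whether all its vertices are $(b_{m+1},\lambda^{10}b_m)$-pinched.

At the first failure, make a *last detour*. It is defined as above, with $b_m$ in place of $b$, and has no successor. Stop testing once $b_m\le\delta_k/(1000\Lambda)$, where $k$ is the batch of the candidate.

**Horns.** A *horn* is a maximal sequence of consecutive stages. It begins with a pair stage or with a detour from a window. It is *open* if it ends at a gate, and *closed* otherwise. Its *end* is its last top, or its site if it has a tip path.

The *core* of a horn is the union of the cores of its stages and its tip path. Its *resolution* $t$ is that of its last stage. Its *size* $\Delta$ is a scale in $[4|P|,8|P|)$ for a pair horn, and $2^{20}b$ or $2^{20}b_m$ otherwise.

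### 4.2 Analysis

**Lemma 4.1.** A detour that is not stuck has a walk of length at most $5L$ from $y$ that avoids $B(y',B/10)$ and ends at a $(B/100,L)$-mark of $y'$. We call it the bypass of the detour.

*Proof.* If $d(x,y')\le B/2$, follow $\nu$ from $y$ to the bypass of $x$, and then follow that bypass.

Otherwise, $\nu$ avoids $B(y',B/10)$ after $y$, because $d(y,y')$ and $d(y,x)$ differ by at most $B/10$. From a node, follow $\nu$ to $g$. From a window, follow $\nu$ to the pinched vertex $1000b$ further on. Then continue to $\mathrm{top}_b(B(y,2^{14}b))$, as in the proof of Lemma 2.4(a). For a last detour, use $b_m$ in place of $b$. ∎

All successors of a state lie within twice its scale of it. Within a horn, every second context has an annulus disjoint from the others so chosen. Contexts recorded at different phase changes also have disjoint annuli.

The heaviness rule therefore gives the following bounds.

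- A horn has at most $2r+3$ stages.
- There are at most $r+1$ phase changes.
- A pair horn has $\Delta/t\le\mu^{100r}$.
- A horn that starts from a window of phase $n$ has $\Delta/t\le\lambda_n^6$. Its contexts have $L\le\lambda_n^{10}\Delta$.

**Lemma 4.2.** A ball of radius $\kappa\varrho$ contains boundedly many sites of scale $\varrho$ of a given kind and phase. Hence (∗) holds for these candidates.

*Proof.* Let $x$ be the center. Consider the states that witness the heaviness of these sites.

*They carry boundedly many contexts.* Among their ancestors of scale at least $\kappa\varrho$ that have just recorded a context, take one of least scale $\varrho'$. It was not heavy, and its test saw all the ancestries in question. So the contexts far above $\varrho'$ include no $r$ disjoint annuli. The remaining contexts are within a bounded factor of $\varrho'$ or of $\varrho$.

The *thread* of a state follows its ancestry from the first node, along the geodesics $\nu$ and the detours. Let $T_a$ consist of $r$ witnessing threads, joined to the site. Lemma 4.1, or the open vertex of a switch, supplies the walks for Lemma 2.5. It remains to check condition 3.

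Let a direct path meet a thread. We claim that, just after the next context of that thread, its position is one of boundedly many, up to $1/1000$ of its scale. We may fix the scale of that context.

- Suppose the path meets a detour, or passes near its start. Cover the relevant part of the path by boundedly many balls at the resolution of the detour. The new node is in the Up set of a center, or within a few resolutions of one.
- Suppose the path meets a geodesic $\nu$ that carries windows. Use the first vertices of the nested windows as checkpoints. By Lemma 2.4(a), the path passes near each of them, down to a bounded multiple of the scale of the context. Boundedly many applications of Lemma 2.4(b) then locate the start of the detour, up to $b$, or the new window, up to $b/\lambda^3$. For a detour, Lemma 2.1 then gives its top.

Add geodesics from these positions to $x$ as new direct paths, and repeat for each further context. After the last context, the same argument places the end of the thread within $O(\varrho)$ of boundedly many geodesics. Each passes near boundedly many sites. ∎

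## 5 Zones and labels

### 5.1 Zones

Let $g=\mathrm{top}_{R/\mu}(B(u,R))$, and let $\nu$ be a geodesic from $u$ to $g$. Call $u$ *clear at $R$* if both of the following hold:

- $B(g,R/100)\not\subseteq B(u,R)$;
- the vertices of $\nu$ at distance between $R/\mu^{12}$ and $0.9R$ from $u$ are $(R/\mu^{23},\mu^{20}R)$-pinched.

We use three kinds of objects.

- **Horns.** We admit all horns, with one exception. An open pair horn for $u,v$ without a detour is admitted only if $u$ is not clear at $\mu^{20+2k}\Delta$ for some $0\le k\le1000$.
- **Porches.** Suppose $u$ is clear at $R$, but not at $\mu^{2k}R$ for some $10\le k\le1000$. The *porch* is the single stage with region $B(u,R)$, core $B(u,R/100)\cup\nu$ and gate $g$. It has $\Delta=2R$ and $t=R/\mu$.
- **Balls.** For a beacon $w$ of radius $2^{10}\Delta$, the core is $B(w,\Delta)$, the end is $w$, and $t=\Delta/\lambda_*$.

A highway of batch $k$ is *protected* from the sizes $\Delta\le\delta_k/\Lambda$. Discard every horn or porch whose core comes within $100t$ of a highway protected from its size.

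The *signature* of an object records its kind, phases, reason for ending, and the ratios of all its scales. It also records the following colors.

1. The $\chi$-color of each top.
2. For each top $\tilde y$ followed by a stage from a node of scale $R'$, a color that separates $\tilde y$ from certain other tops $y$. These are the tops of regions, with the same parameters, that contain a ball of radius $R'/2000$ around a point of the later stages of $\tilde y$.
3. For a closed horn, a color that separates ends within distance $10^6$ times the sum of $t$ and the bound on the tip path.
4. For a ball, the position of its beacon along the highway, modulo $2^{20}\mu$.
5. The type of the end at resolution $\Delta$, for $A=M$.
6. A *counter color*, defined in the proof of Lemma 5.5.

Boundedly many colors suffice in item 2. The later stages are determined by $\tilde y$, so by Lemma 2.1 the constraints form a digraph of bounded outdegree.

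Boundedly many colors also suffice in item 3. For stuck stages, use Lemma 2.1. For heavy nodes, use Lemma 4.2. A last detour starts within $b_m$ of one of boundedly many candidates, by Lemma 2.4, and then Lemma 2.1 applies.

A *zone* is the union of all objects, called its *members*, with the same size, signature and end. Its *toll* is $H=\Delta^2/t$. Its *wall area* is $B(w,2\Delta)$ for a ball. Otherwise the wall area is $N(\mathrm{core},4t)$, with $B(g,2\cdot10^5t)$ removed if the zone has a gate $g$.

We repeatedly use the following fact. Let $q$ be a core vertex of a stage of resolution $t'$ and top $y$. Then the region contains the ball of radius $\min(d(q,y),R')-3t'$ around $q$. Here $R'$ is 50 times the scale of the next node, or half the radius of the region for a last stage.

Consequently, if a stage from a node $y$ of scale $R$ is not stuck, its top is at least $0.3R$ from all earlier stages. If that top is a gate, earlier stages come within $20t$ of $\nu$ only inside $B(y,0.52R)$.

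**Lemma 5.1.** Distinct zones of the same size and signature have cores more than $1000t$ apart, except within $10^5t$ of both gates.

Moreover, let $y$ be the last node, of scale $R$, of an open horn in a zone. Every walk in $N(\mathrm{core},5t)$ that goes from within $5t$ of a non-final stage of this horn to $B(g,R/4)$ meets $B(y,0.53R)$.

*Proof.* For balls, use item 4 and separation.

Otherwise, let $q$ be on stage $k$ of one member and $\tilde q$ on stage $l\ge k$ of another, with $d(q,\tilde q)\le1000t$. Let $y$ and $\tilde y$ be their $k$-th tops, at resolution $t'$.

If $l=k$, then either the two regions intersect, so $y=\tilde y$, or both vertices are within $10^4t'$ of their tops.

If $l>k$ and the next node has scale $R'$, then item 2 gives $y=\tilde y$ unless $d(q,y)\le R'/1000$.

In each exceptional case, the next regions intersect, and so the next tops coincide. A top determines the rest of its horn. So different ends can occur only when $k$ is the last stage and the contact is near the last tops or the tip paths. For closed horns, item 3 excludes this. This proves the first claim.

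For the second claim, consider the moment when the walk leaves the non-final stages of the members with last node $y$. It may pass to their common last stage, which happens within $0.53R$ of $y$. Or it may pass to a member with a different last node. By the above, that happens within $R/500$ of $y$. ∎

The next lemma says that zones occur only where geodesics have bypasses.

**Lemma 5.2.** Let $z$ be a vertex of a directed geodesic $\sigma$, within $40t$ of the wall area of a zone. Assume that $\sigma$ extends over the ranges below.

(a) Suppose the zone is a ball, or its horns are closed or contain a detour. Let $b\le t/1000$. Let $L$ be at least $2^{20}\Delta$, and at least ten times the range $L$ of each of its detours. Then some vertex between $100t$ and $1000\Delta$ after $z$ is $(b,L)$-open.

(b) For every zone, some vertex within $M\Delta$ after $z$ is $(t/\mu^5,1000M\Delta)$-open.

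*Proof.* Suppose all these vertices are pinched. For a ball, the beacon is a mark of the vertex $100\Delta$ after $z$. A short path from $z$ to the beacon is then a bypass, a contradiction.

Otherwise, we first show that *$\sigma$ follows each stage to its top*. Suppose $\sigma$ is near the core of a stage of resolution $t'$, well inside its region. Let $x$ be the last vertex before $B(x,10b)$ first leaves the region. The top is a mark of $x$, so the core path to the top passes within $b$ of $x$. That path comes so close to the boundary only near the top. Hence $x$ is within $4t'$ of the top, and therefore well inside the next region.

*An open horn with a detour.* We reach a vertex $x$ within $4t$ of the gate. Leave $\sigma$ where it began to follow the last stage. Go back along the horn to the start of the preceding detour, and then take its bypass. This walk avoids $B(x,b)$ and ends at a mark of $x$, a contradiction.

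*A closed horn.* Let $m$ be $10^5$ times the sum of $t$ and the length of the tip path. Then $\sigma$ comes within $m$ of the last top. Let $x$ lie $100m$ further on.

The core of the last stage avoids $B(x,b)$, since otherwise $\sigma$ would return to the last top. If that stage is stuck, its top or its starting node is a mark of $x$. If not, its bypass leads to a mark of $x$. Either way $x$ is open. This proves (a).

For (b), it remains to treat porches and open pair horns without a detour. There, $\sigma$ passes within $3\Delta$ of a vertex $u$ that is not clear at some scale $R\ge\mu^{20}\Delta/2$.

As above, $\sigma$ follows the geodesic $\nu$ of that test, within distance $b$, until it leaves $B(u,R)$. So the first condition for being clear holds, and $\nu$ has an open vertex. The bypass of that vertex, prefixed by a walk from $z$ through $u$, also bypasses a nearby vertex of $\sigma$. ∎

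### 5.2 Labels

A *label* specifies:

- a scale $Q$, up to multiplication by powers of $\Pi$;
- a cell color;
- a ratio $\varphi/Q\in[\Lambda^{-5p},1/100]$, where $\varphi$ is called the *floor*;
- unless the label is *blank*, a signature and a ratio $\Delta/Q$, with $100H\le Q$ and $\varphi\le t/\lambda_*^2$.

It *names* all cells of that color at those scales with $\varphi\ge\Pi^6$, up to a fixed largest scale $\Pi^2\operatorname{diam}(G)$.

A *plan* is a list of at most $r+3$ labels whose scales differ by factors of at least 16, modulo powers of $\Pi$. There are boundedly many plans.

Fix a plan, and process the named cells by decreasing scale. A $Q$-cell is *active* unless it lies within $Q'/4+Q$ of an active $Q'$-cell of another label, with floor $\varphi'<Q\le Q'$. A zone is *active* if its end lies in an active cell and it has the prescribed size and signature.

The *territory* of a cell is its $Q/8$-neighborhood. It contains the zones of that cell, with a wide margin. A cell, with its zones, is *small* for another cell if its scale is at most the floor of the other.

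If two active territories meet, one is small for the other. By induction, a connected union of active territories has diameter at most ten times its largest scale. Indeed, a chain of small territories cannot reach a second territory that is not small.

Relative to an active cell, we make two definitions.

- The *hull* of a set is its smallest superset that contains every small active territory that it meets.
- A vertex is *free* if it is more than $100Q'$ from the center of every small active $Q'$-cell.

**Observation 5.3.** The hull of a set lies within $10\varphi$ of the set.

**Observation 5.4.** Every geodesic of length $\lambda_*\varphi$ has a free vertex. This follows by iterating Corollary 2.3.

### 5.3 Routes meet few zones

A ball zone *has ports* if its highway is protected from its size and extends at least $2\Delta$ on both sides of its center.

A zone *obstructs* a walk if the walk meets its wall area. Complete passages along the highway through a ball with ports are not counted.

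**Lemma 5.5.** Any two vertices at distance $d$ are joined by a walk of length at most $(1+\varepsilon')d$ with the following property. For every plan and every $H^*$, the active zones of toll at most $H^*$ that obstruct it have total size at most $\varepsilon'd/100+O(H^*)$.

*Proof.* Induct on $d$. If $d\le\Pi^2$, take a geodesic. Otherwise, join the routes of the two legs, and fill the gaps by induction. Let $\Gamma$ be the total gap weight. Lemma 3.2 gives the length bound.

Within a gap of weight $\gamma$, zones with $t\le100\gamma$ contribute $O(\mu^{200r}\gamma)$, by induction. This sums to a negligible amount. For all other zones, the filling stays within $t/50$ of the ends of the gap.

Fix one label and one of its scales. Put $W=M\Delta$ and $b=t/\mu^5$, and choose $i$ with $s_{i+4}\le b<s_{i+5}$. Rounds after $i-3$ move a route by much less than $t$. So we examine the route after round $i-3$.

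Call the rounds from $i+30$ to $i-3$ *recent*. Let $\gamma_i$ be the weight they create, and $f_i$ the length they remove from pieces. A leg of index at most $i+30$ counts as removed. A gap is *big* if its weight is at least $t/100$.

By item 5 and Lemmas 2.2 and 5.1:

> (†) A walk of length at most $W$ and slack at most $\Delta$ comes within $t$ of zones of this label and scale of total size $O(H)$.

*Express paths next to a big gap.* Suppose the highways of such a path are protected from $\Delta$. Then they meet only balls on those same highways. These obstruct only near the ends of the highway subpaths, and we charge them to the adjacent gaps.

Each label has at most one other scale that is not far larger than the express path. At that scale, (†) and Lemma 2.6 give a cost of $O(H)$ per length $W$, plus $O(H)$.

*Stretches.* Remove those express paths, and cut the route at all gaps created before the recent rounds. Each remaining portion comes from a single piece of an arc $\sigma$. The portions have total slack $O(\gamma_i)$, by Lemma 3.2(b) and because cutting never increases total slack.

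Divide the portions greedily into *stretches* of length at most $W$ and slack at most $\Delta$. A stretch is *regular* if it has length $W$, has gap weight at most $t/100$, and contains a vertex of $\sigma$ that was not removed. Such a vertex is $i$-pinched.

A stretch is *typical* if it and its $10^7$ neighbors on each side are regular. The number of other stretches is

$$O\big(1+\#\text{big gaps}+\gamma_i/t+f_i/W\big).$$

Call a vertex of $\sigma$ *loud* if it is $(b,1000W)$-open. Suppose no vertex of $\sigma$ within $10W$ of a typical stretch is loud. By Lemmas 2.4(a) and 3.2(b), the stretch stays within $3t$ of $\sigma$. By Lemma 5.2(b), it then meets no wall area. It remains to count typical stretches near loud vertices.

*The counter color.* A *trail* is a subpath of an arc with $i$-pinched vertices at spacing at most $2W$.

Suppose two trails start within $1000W$ of each other. We claim that each passes within $s_{i+1}$ of every $i$-pinched vertex $x$ of the other, except within $10^5W$ of the start or beyond $10^5W$ before the end of the shorter trail.

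By induction along the trails, they are within $1000W$ of each other at some place between $10^4W$ and $2\cdot10^5W$ before $x$. Cross there to the other trail. Follow it to an $i$-pinched vertex $10^4W$ beyond the position of $x$. Continue to a common mark, as in Lemma 2.4(a). This walk must meet $B(x,s_{i+1})$, and only its part on the other trail can do so. This proves the claim.

Define a digraph on the $128W$-cells. Put an edge $c\to c'$ if some trail satisfies all of the following:

- it starts within $20W$ of $c$;
- it has at most $W$ vertices that are not $i$-pinched;
- it has a loud vertex $q$ within $20W$ of $c'$, at least $10^6W$ from both its ends.

This digraph has bounded outdegree. Fix $c$, and let $\sigma_0$ be the longest such trail. For a loud vertex $q$ of another such trail, measure positions from an $i$-pinched vertex shortly before $q$.

Suppose a vertex of $\sigma_0$ within $b/4$ of the position of $q$ were $i$-pinched. By the claim, it would be within $b/3$ of $q$. The bypass of $q$, entered at the earlier common vertex, would then bypass it too. So $\sigma_0$ has $b/2$ consecutive vertices near $q$ that are not $i$-pinched. This happens at only $O(W/b)$ places.

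Color the digraph properly with boundedly many colors. The counter color of a zone is the color of the cell containing its end.

Now take two zones of our label, met at least $10^7W$ apart within one sequence of typical stretches. Their cells are distinct and have the same color, so they are not joined by an edge. Hence more than $W$ vertices of $\sigma$ between them, or shortly after the second, were removed. So such zones are met by $O(f_i/W)$ typical stretches, plus $O(1)$ per sequence.

By (†), the cost of this scale is $O(H)\cdot(1+\#\text{big gaps}+\gamma_i/t+f_i/W)$.

Each round is recent for $O(1)$ labels and scales. So $\sum f_i=O(d)$ and $\sum\gamma_i=O(\Gamma)$. The total cost is

$$O\big(H^*+\mu^{200r}\Gamma+\mu^{100r}d/M\big),$$

as required. ∎

## 6 Constructing a spanning tree from a plan

### 6.1 Construction

We spread a fire through $G$, and write $\tau(z)$ for the time at which $z$ burns. Fire crosses an edge in one unit of time, waiting first if the edge is closed. Each vertex keeps the edge by which it first burns.

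An active zone is *detected* at the first time $t_0$ at which a vertex $e$ of its detection set burns. The detection set is $B(w,2\Delta)$ for a ball. Otherwise it is $N(\mathrm{core},5t)$, together with $B(g,200t)$ if there is a gate.

At time $t_0$ we choose an unburnt set $S$. All edges into $S$ are closed until time $t_0+100\Delta$, with the exceptions listed below. After that time the zone imposes no restriction.

A *holder* is a free vertex $x$ on a shortest path from $e$ to the core. It lies at distance between $2t$ and $2.5t$ from the core, or about $0.2\Delta$ for a ball. Let $C^+$ be the union of the balls $B(z,\min(d(z,x),t)/5)$ over the vertices $z$ after $x$ on this path. Define $C^-$ likewise for the vertices before $x$.

Since $x$ is free, no connected union of small territories meets both $C^+$ and $C^-$. So the hulls below avoid $x$ and $C^-$.

An *outlet* is a free vertex that we set on fire at time $t_0+40\Delta$. The edge it contributes to the tree is the edge from the *attachment* into $S$. The attachment is the holder, unless stated otherwise.

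**Closed horns.** Take a holder. Let $S$ be the hull of $N(\mathrm{core},t)\cup C^+$. Put the outlet on the core, within $t$ of the end.

**Open horns and porches.** Let $R$ be the radius of the last region. Let $t_g$ be the first time at which a vertex of $B(g,200t)$ burns.

- If $e\in B(g,200t)$, or the nearest core vertex to $e$ is within $0.15R$ of $g$, put $F=R/5$. Use no holder and no outlet.
- Otherwise, put $F=10^6t$ and take a holder. Put the outlet on the last stage of a member containing that nearest vertex, at distance about $0.11R$ from $g$. Cancel the outlet if $t_g$ comes first.

Let $S$ be the hull of $(N(\mathrm{core},t)\setminus B(g,F))\cup C^+$, where $C^+$ is empty if there is no holder.

For a horn, edges entering $S$ inside $B(g,F+5t)$ open at time $t_g$. Also, edges of $S$ that leave the hull of $B(g,5R)$ close at time $t_g+40R$.

For a porch, an edge entering $S$ at $y$ opens at time $t_g+d(g,y)-1000t$.

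**Balls.** Put the outlet on the highway $P$, within $t$ of the center. A ball without ports is treated like a closed horn.

Otherwise, choose two free vertices of $P$, one on each side of the center, as *ports*.

- If the path from $e$ comes within $t$ of $P$ at distance at least $1.1\Delta$ from the center, put the ports at distance about $1.05\Delta$. Use no holder.
- Otherwise, put the ports at distance about $1.5\Delta$, and take a holder.

Let $S$ be the hull of $N(\mathrm{core},t)$, $C^+$, and the part of $P$ strictly between the ports.

If a port $a$ burns before time $t_0+20\Delta$, it is the attachment. The other port $a'$ then burns at time $\tau(a)+d(a,a')$, unless it burns earlier. If no port burns before $t_0+20\Delta$, both burn at that time. A port burnt in one of these ways contributes its edge of $P$ into $S$.

**The root.** Take an active zone whose cell has the largest scale. Declare it detected at time $-40\Delta$, without a holder. Its outlet is the root. If there are no active zones, any root will do.

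Let $T$ consist of all contributed edges.

### 6.2 Analysis

A zone delays the fire along a walk by at most $100\Delta$ in total. The two ports of a ball satisfy $|\tau(a)-\tau(a')|\le d(a,a')$. So Lemma 5.5 gives the following.

**Lemma 6.1.** Suppose no zone of toll above $H^*$ delays the fire within distance $2d(z,z')$ of $z'$. Then

$$\tau(z)\le\tau(z')+(1+2\varepsilon')\,d(z,z')+O(H^*).$$

Larger zones close no edge inside an active territory, since their sets are hulls. So inside a territory, only its own zones and the small zones matter.

Apply Lemma 6.1 to pieces of length $t/10$. It shows that fire moves at almost unit speed along any path that stays $t/5$ away from the closed edges of these own zones. Near a free vertex, use pieces whose length is a tenth of their distance to it. These pieces meet only zones of proportionally small toll. So fire passes through $C^-$ or $C^+$ with an extra delay of $O(t)$.

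We define the *walk* of a vertex by tracing the fire backward.

- An ordinary vertex moves along its edge.
- An outlet *jumps* to the attachment. It does so along the reverse of the walk that leads from the attachment's neighbor in $S$ to the outlet.
- A port burnt by the port rule jumps to the attachment through the outlet.

The next lemma shows that these jumps exist.

**Lemma 6.2.** For every active zone:

(a) All core vertices burn by time $t_0+50\Delta$.

(b) In a closed horn or a ball, the walks of core vertices reach the outlet inside $S$.

(c) In an open horn, the walk of a vertex of a non-final stage shadows the window of that horn. It does so before it reaches the outlet or leaves $S$.

(d) All jumps exist. Their lengths are at most the corresponding time differences, and their vertices burn during $[t_0,t_0+100\Delta]$.

Consequently, $T$ is a spanning tree.

*Proof.* Induct on the scale of the cell. By Lemma 5.1, other zones of the same label do not interfere.

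From $e$, the fire reaches the holder, a port or the gate by time $t_0+5\Delta$. From the outlet or the gate, it follows the core. In an open horn, every core path has left $B(g,6R)$ for good after length $30R$, so the extra closing does not stop it. This gives (a).

Part (b) holds because the outlet is the only source of fire in $S$.

For (c), the walk ends at the outlet or leaves $S$, within $0.21R$ of $g$. By the extra closing, its part after first entering the hull of $B(g,5R)$ has length at most $42R$. By Lemma 5.1, this part meets $B(y,0.53R)$.

Extend it from there back to $y$, and forward to $g$, which is a mark of all neck vertices. The extensions avoid the window. So the walk shadows the window.

For (d), we must show that the walk of the attachment's neighbor $x'$ reaches the outlet. This is clear for closed horns and balls.

In an open horn, suppose instead that this walk leaves $S$ near the gate. As in (c), it passes next to the neck vertex at distance $0.12R$ from $g$, on the member containing the outlet. The vertex it visits there burns within $0.02R$ after the outlet. But fire from the gate starts no earlier than the outlet, and needs time $0.11R$ to get there. This is a contradiction.

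In a porch, fire from the outlet reaches $x'$ within time $d(g,x')-0.08R$. Fire entering from outside needs time at least $d(g,x')-1000t$ after $t_g$.

So the walk of $x'$ reaches the outlet, with length at most $10\Delta$. The waiting time pays for this jump.

In a ball with ports, every smaller zone that meets $P$ is again a ball with ports on $P$. So fire spreads along $P$ from the outlet with no delay at all. The jump between the ports therefore has length exactly $d(a,a')$.

Finally, every vertex other than the root contributes one edge, and its walk leads to the root. So $T$ is a spanning tree. ∎

**Corollary 6.3.** If $z$ precedes $z'$ on a walk, the length between them is at most $\tau(z)-\tau(z')+200\Delta^*$. Here $\Delta^*$ is the largest size of a zone whose jump on this walk contains $z$ or $z'$.

## 7 Proof of Theorem 1.2

The cover consists of the trees of all plans. Fix original vertices $u,v$, their geodesic $P$, and their pair horn, of size $\Delta$. We first choose a plan, without reference to the fire. We then analyze its tree.

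### 7.1 Choosing the labels

To *select* an object at scale $Q$ means to add the label given by its zone and by the $Q$-cell of its end.

If a window of scale $\ell$ and phase $n$ comes next, the floor is $\ell/\lambda_n$. Otherwise the floor is $t/\lambda_*^2$.

If a horn was discarded, we select instead a ball of eight times its size, around a beacon on the highway responsible. Selecting a ball or a closed horn completes the plan.

**The first labels.** If the pair horn is admitted, select it, with $Q=128H$.

Otherwise, let $R_k=\mu^{20+2k}\Delta$. Let $J>1000$ be the first index for which $u$ is not clear at $R_J$. It exists because $G$ is finite.

Select the porch of $u$ at some $R_k$ with $J-900\le k\le J-10$, taking $Q=\mu^2R_k$. This porch was not discarded, since a nearby protected highway would give a beacon that violates the test at $R_{k+1}$.

Then add a blank label for the cell of $u$ at scale $\mu^{50}\Delta$. Choose $k$ so that the two scales differ by a factor of at least $\mu^{100}$, modulo powers of $\Pi$.

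Unless the plan is complete, continue with the window of the pair horn.

**Descent.** At a window $V$ of scale $\ell$ and phase $n$, stop if $\ell\le\Pi^9$.

Otherwise, choose $Q=\ell/(2^{10j}\lambda)$ with $0\le j\le r+3$, differing from all earlier scales as a plan requires. Forbid the following:

1. the cells named by earlier labels, at scales in $(\ell/\lambda^3,\ell/\lambda]$;
2. at scale $Q$, certain colors for each earlier selected cell $c$, of scale $Q_c$. Take the scale $Q'\in(Q_c,\Pi Q_c)$ congruent to $Q$. Forbid the colors of the $O(1)$ many $Q'$-cells within $Q'/4+Q_c$ of $c$.

Choose $V'$ by Corollary 2.3, and follow its transition in Section 4.1.

- If $V'$ is thin, continue with $V'$.
- After a detour, select the resulting horn at scale $Q$. If it is open, continue with its window.
- After a switch that is not heavy, add a blank label for the $Q$-cell of $x$. Continue with the new window.
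- After a heavy switch, select the last detour at scale $Q$, if there is one. Otherwise select the ball given by the following claim, also at scale $Q$.

**Claim 7.1.** If all the tests on $V^*$ succeed, then a highway of batch at least $k$ passes within the final radius $b_m$ of a vertex of $V^*$. Here $k$ is the batch of the candidate. Hence some ball of size $\delta_k/\Lambda$ contains the $b_m$-ball around that vertex.

*Proof.* By Lemma 2.4(b), the candidate runs within $O(b)$ of $V$, from before $V^*$ to after it.

Let $\eta$ be the bound in Lemma 2.6 on the slack and gap weight of its express path. Repeated use of Lemma 2.4(a) shows that the express path shadows $V^*$, down to a radius below $\eta$.

The express path has at most $p^4$ parts. So one of its highways passes within $2\eta$ of two vertices of $V^*$ that are more than $\lambda^{10}\eta$ apart. A highway has no slack. So Lemma 2.4(a) applies to it at every smaller radius $b_m$. ∎

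At most $r+3$ labels are used.

**Claim 7.2.** All selected cells are active.

*Proof.* Argue in order of decreasing scale. Condition 2 prevents a later label from deactivating an earlier selected cell. The porch label and the first blank label do not deactivate each other, by the choice of their scales.

Suppose an active $Q'$-cell of an earlier label deactivates a selected $Q$-cell. Let $c$ be the preceding selected cell, with scale $Q_c$ and floor $\varphi_c\ge Q$.

- If $Q'\le\varphi_c$, condition 1 excluded that cell.
- If $\varphi_c<Q'<Q_c$, then $c$ deactivates it.
- If $Q'=Q_c$, its floor is at least $Q$, so it cannot deactivate a $Q$-cell.
- If $Q'>Q_c$, it also deactivates $c$.

Each case is a contradiction. ∎

### 7.2 Reaching the first window

**Lemma 7.3.** The walks of $u$ and $v$ have initial parts of total length at most $(1+\varepsilon/2)|P|$ that either meet, or both shadow the window of the pair horn.

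*Proof.* Suppose first that the pair horn, or a ball in its place, was selected. Fire from the gate or the outlet reaches a vertex of $P$ within time $4\rho$, and then spreads along $P$ at almost unit speed. Lemma 6.2 gives the claim.

Now suppose the porch at $R_k$ was selected. Let $\nu_j$ be the geodesic of the test at $R_j$, and let $x_j$ be its vertex at distance $R_j/1000$ from $u$. We prove the following by downward induction on $j\le k$.

> $(C_j)$ The walk of each $z\in B(u,R_j/10^4)$ reaches $B(x_j,R_j/\mu^{23})$ within length $\mu^{15}R_j$.

*Base case.* We have $\tau(z)\le t_g+|\nu_k|+R_k/5000$.

Follow the walk of $z$ to the outlet, or to the vertex $w$ where it leaves $S$. In the second case $w$ is not inside $B(u,R_k/100)$, and $\tau(w)\ge t_g+d(g,w)-1000t$. So $d(w,g)\le|\nu_k|-R_k/200$.

In both cases, a geodesic from the end of the walk to $g$ avoids the pinch at $x_k$. So the walk itself passes through it.

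*Large zones near $u$.* Assume $(C_{j'})$ for all $j'>j$. Consider a zone that is small for the porch, has $t\ge R_j$, and whose wall area comes within $R_j$ of $u$.

It cannot have a later label. Such zones have $\Delta'/t\le\mu^6$, where $\Delta'$ is their size. So Lemma 5.2(a) would contradict the test at the first $R_{j'}\ge2000\Delta'$.

So it is a porch, with some radius $R'$ and gate $g'$. We show that it never delays the fire and has no outlet. Treat such porches by decreasing size.

Take $j'$ with $R'\in(R_{j'}/\mu^4,R_{j'}/\mu^2]$. As in Lemma 5.2, $\nu_{j'}$ passes within $4t$ of $g'$. Let $x$ lie $50t$ further on. The core of the porch avoids the pinch at $x$, since otherwise $g'$ would be a mark of $x$ with a bypass.

Let $z$ be in the detection set, outside $B(g',200t)$. Go from $\nu_{j'}$ to $g'$, along the core to $z$, along the walk given by $(C_{j'})$, and then on to the top of $\nu_{j'}$. Only the walk of $z$ can meet the pinch at $x$. So that walk passes within $55t$ of $g'$.

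By Corollary 6.3, $z$ is not the first vertex detected. Hence detection occurs at the gate, and there is no outlet. Likewise, $\tau(z)\ge t_g+d(z,g')-200t$ throughout the detection set. So every edge into $S$ is open when the fire arrives.

*Inductive step.* The walk given by $(C_{j+1})$ extends along $\nu_{j+1}$ to a mark of $x_j$. So it passes through the pinch at $x_j$.

By the previous paragraphs, only zones with $t<R_j$ cause delays or jumps here. These have toll at most $\mu^{12}R_j$. Lemma 6.1 and Corollary 6.3 give the length bound in $(C_j)$.

*Conclusion.* By $(C_0)$, the walks of $u$ and $v$ pass through the pinch of $\nu_0$ at distance $\mu^9\Delta$ from $u$. This lies in the territory of the blank cell, where only small zones matter. So they get there within length $2\mu^9\Delta$.

Extend these walks back through $P$ to the node of the pair horn. Extend them forward to a common mark, as in Lemma 2.4(a). The extensions avoid the neck, so the walks shadow the window.

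The window is within $2\rho$ of $P$. Lemma 6.1 and Corollary 6.3 give the length bound. ∎

### 7.3 The two walks meet

We maintain two walks that shadow the current window $V$ at radius $b=\ell/\lambda^{20}$.

**Passing to a thin subwindow $V'$.** Take the subwalks from just before $V'$ to just after it. We claim that only zones of toll at most $\lambda^{12}\ell$ cause delays or jumps there.

The window lies in the current territory. If the current label is not blank, the window is also well inside the set $S$ of its horn. So only small zones matter.

- For earlier labels, condition 1 removed all cells of scale above $\ell/\lambda$.
- For later labels, $\Delta'/t\le\lambda^6$, where $\Delta'$ is the size. Suppose $t>\ell$. Then $V$ lies in the middle third of an earlier window of this phase, of length between $3000\Delta'$ and $3000\lambda^2\Delta'$. That window is thin, so Lemma 5.2(a) keeps the zone away from $V$.

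This proves the claim. By Lemma 6.1 and Corollary 6.3, the subwalks have length $O(\lambda^{12}\ell)$. By Lemma 2.4(a), they shadow $V'$.

If instead we stopped because $\ell\le\Pi^9$, take the same subwalks around any subpath $V'$ of the middle third. They lie in a ball of $G$ that is a tree. So both contain the midpoint of $V'$, and they meet.

**A switch that is not heavy.** In the new blank territory, all tolls are much smaller than $b$. So the subwalks from $100b$ before $x$ to $100b$ after it have length $O(b)$. By Lemma 2.4(a), they shadow the new window at radius $b/\lambda^3$. This is below the radius required in phase $n+1$.

**A detour.** Both walks visit $B(y,b)$, which lies in the core of the selected zone. Continue with the walks of the two visited vertices. By Lemma 6.2, these meet at the outlet, or shadow the next window. This adds at most 200 times the size of that zone to the total length.

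**A heavy switch.** In the new territory, only the small zones and the zones of the last label matter. At each successful test, their tolls are at most $\lambda^4b_m$.

By Lemma 6.1, Corollary 6.3 and Lemma 2.4(a), shadowing at radius $b_m$ therefore improves to radius $b_{m+1}$. So both walks visit the core of the selected last detour or ball. By Lemma 6.2(b), the walks of the visited vertices meet.

In every case the walks eventually meet. At most $r+1$ zones are selected during the descent, and each has size below $|P|/\mu$. With Lemma 7.3, this gives $d_T(u,v)\le(1+\varepsilon)\,d(u,v)$.

The number of plans depends only on $r$ and $\varepsilon$. This proves Theorem 1.2. ∎

## 8 Algorithmic applications

Both deductions follow those made for doubling graphs in [CCL+25].

**Corollary 8.1 (Light tree covers).** Every $K_r$-minor-free graph has a spanning $(1+\varepsilon)$-tree cover with $O_{r,\varepsilon}(1)$ trees, whose total weight is $O_{r,\varepsilon}(1)$ times that of a minimum spanning tree.

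*Proof.* By [BLW17], the greedy $(1+\varepsilon/3)$-spanner has weight $O_{r,\varepsilon}(1)$ times that of a minimum spanning tree. It is a subgraph, and so is $K_r$-minor-free. Apply Theorem 1.2 to it with $\varepsilon/3$. ∎

**Corollary 8.2 (Path-reporting oracles).** Every $n$-vertex $K_r$-minor-free graph has a data structure of $O_{r,\varepsilon}(n)$ words that returns a $(1+\varepsilon)$-approximate distance in $O_{r,\varepsilon}(1)$ time. It also reports a path of that length in constant time per edge.

*Proof.* Store parents, depths and a lowest-common-ancestor structure for each tree of the cover. Query all the trees, and report the path in the best one. ∎
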